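# Coalescence of last-passage geodesics in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that geodesics coalesce in directed last-passage percolation on $\mathbf Z^\nu$, in every dimension $\nu\ge2$, for a class of i.i.d. weights that includes the exponential distribution. Geodesics from two given sites to a distant point in an interior direction merge within a tight distance. The semi-infinite geodesics of every nonanticipating Busemann function form a single tree. No hypothesis is made on the limit shape or on fluctuation exponents. The proof couples two height functions that differ by a bounded defect and compares their maximizers.

## 1. Introduction

We study a basic question about random growth in several dimensions. Two optimal paths start at nearby sites and head for the same distant target. Do they merge after a bounded number of steps? Equivalently, do nearby points of a growing interface inherit their heights from a common recent ancestor?

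In the plane much is known. Coalescence was proved for first-passage percolation by Licea and Newman [13], for the exponential corner growth model by Ferrari and Pimentel [8], and in a general form through Busemann functions in [6, 9]. Quantitative bounds appear in [7]. These proofs trap geodesics between other geodesics, or use exact formulas. Recent work on bigeodesics and limit shapes [11, 16] is also planar.

Neither tool is available in three or more dimensions. Generalized Busemann functions exist there [10], and a theory of their geodesics is part of the program of Bakhtin and Khanin [4]. Alexander [3] bounded the density of geodesics in general dimension, assuming curvature of the shape and the existence of a positive fluctuation exponent. Coalescence itself has, to our knowledge, remained open for every i.i.d. lattice model outside the plane. We prove it for the directed model in all dimensions.

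Our coupling of height functions resembles a device from Seppäläinen's multidimensional growth model [18]. Heights are defined by a variational formula over directed paths. Two height functions that differ by a bounded defect are driven by the same noise, and the defect is read off from the maximizers of the formula [18, Lemma 9.1]. In that paper the device shows that defects follow macroscopic characteristics. We apply it in Theorem 4.4. Our main argument works on the microscopic scale, with defects created by resampling a few levels of the environment.

The argument has three steps.

1. If two geodesics stay disjoint, a defect at any level has a fixed chance of moving the maximizer from one to the other.
2. Resampling preserves the law of the environment. This is compatible with step 1 only if the number of sites on paths within $s$ of the optimum grows exponentially in $s$.
3. On a lattice, unusually heavy stretches of path are cheap, at a cost subexponential in their excess weight. With exponentially many competitors, resampling would therefore improve the optimum with substantial probability. Symmetry forbids this.

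Step 2 is a version of the stochastic stability principle for spin glasses and competing particles [2, 17]. The proof of step 3 attaches a rare high peak at one of many space-time locations, an idea that we take from the work of Junk and Lacoin on directed polymers [12]. Modifications of weights along geodesics play a central role in [7, 13].

*Organization of the paper.* Sections 2 and 3 introduce the model and its height function. Section 4 states the theorems and Section 5 discusses their scope. The proofs occupy Sections 6–8.

## 2. Directed last-passage percolation

Fix $\nu\ge2$ and order $\mathbf Z^\nu$ coordinatewise. The *level* of $x$ is $|x|=x_1+\dots+x_\nu$, and $\mathbf L_n=\{x:|x|=n\}$. A path has steps in $\{e_1,\dots,e_\nu\}$. We index its sites by level, so that $\pi_k\in\mathbf L_k$.

The weights $\omega_x\ge0$ are i.i.d. with a density $\varphi$. We assume throughout that, for some $\theta_0,\lambda>0$,

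$$Ee^{\theta_0\omega_0}<\infty\qquad\text{and}\qquad \varphi(u+s)\ge e^{-\lambda s}\varphi(u)\quad\text{for all }u,s\ge0. \tag{1}$$

Exponential weights satisfy (1), as do Gamma weights of shape at least one. Rescaling the weights does not change geodesics, so we take $\lambda=1$. If $A+s\mathbf 1_v$ denotes the image of an event $A$ under adding $s\ge0$ to $\omega_v$, then

$$P(A+s\mathbf 1_v)\ge e^{-s}P(A). \tag{2}$$

The event may also involve auxiliary variables independent of $\omega_v$.

For $x\le y$ let

$$G(x,y)=\max_{\pi:x\to y}\ \sum_{k=|x|+1}^{|y|}\omega_{\pi_k},$$

and set $G(x,y)=-\infty$ otherwise. The maximizing path is almost surely unique. It is the *geodesic* $\gamma(x,y)$.

We use the shape theorem in the form proved by Martin [14]. There is a continuous, concave, homogeneous function $g$ on $\mathbf R_+^\nu$ such that

$$\lim_{\ell\to\infty}\ \ell^{-1}\max_{z\ge0,\,|z|\le\ell}|G(0,z)-g(z)|=0\qquad\text{a.s.} \tag{3}$$

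The function $g$ is nondecreasing, and $EG(0,z)\le g(z)$ by superadditivity.

We also use McDiarmid's inequality [15]. If $F$ is a function of $t$ independent variables, and changing one variable changes $F$ by at most $c$, then $P\{F-EF\ge u\}\le\exp(-2u^2/(tc^2))$.

## 3. The height function

A *profile* is a function $f:\mathbf L_n\to[-\infty,\infty)$. It determines the height function

$$h(x)=\max_{y\in\mathbf L_n}\{G(x,y)+f(y)\},\qquad |x|\le n. \tag{4}$$

Read with time running toward lower levels, (4) describes an interface over $\nu-1$ spatial dimensions with initial state $f$. It is the lattice analogue of formula (7) of [18]. For deterministic $f$, finiteness of $h(x)$ does not depend on the weights. When $h(x)$ is finite, the maximizing path $\gamma^x$ is almost surely unique. Two maximizers that meet stay together.

An *eternal solution* is a random function $h:\mathbf Z^\nu\to\mathbf R$, possibly defined on an enlarged probability space, such that

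$$h(x)=\max_{1\le j\le\nu}\{\omega_{x+e_j}+h(x+e_j)\}\qquad\text{for all }x. \tag{5}$$

Its increments are also called a Busemann function. We call $h$ *nonanticipating* if, for each $n$, its increments on $\mathbf L_n$ are independent of $(\omega_x)_{|x|\le n}$. In that case the maximizing step in (5) is almost surely unique, and following these steps from $x$ produces a semi-infinite geodesic $\gamma^x$.

## 4. The coalescence theorems

For $\delta>0$ let $\mathcal K_\delta=\{z:z_j\ge\delta|z|\text{ for all }j\}$.

**Theorem 4.1.** *For all $a,b\in\mathbf Z^\nu$ and $0<\delta\le1/\nu$,*

$$\lim_{n\to\infty}\ \sup_{z\in\mathcal K_\delta,\ |z|\ge n}P\{\gamma(a,z)\text{ and }\gamma(b,z)\text{ have not met by level }n\}=0.$$

**Theorem 4.2.** *Let $h$ be a nonanticipating eternal solution. Almost surely, $\gamma^a$ and $\gamma^b$ coalesce for all $a,b\in\mathbf Z^\nu$.*

Both theorems follow from an estimate that is uniform over all profiles. Define

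$$\varepsilon_n(K)=\sup P\{\gamma^a\cap\gamma^b=\emptyset,\ |h(a)-h(b)|\le K\}.$$

The supremum is over distinct $a,b\in\mathbf L_0$ and deterministic profiles on $\mathbf L_n$ for which $h(a)$ and $h(b)$ are finite.

**Theorem 4.3.** *For every $K<\infty$, $\varepsilon_n(K)\to0$ as $n\to\infty$.*

It also follows that a bounded defect in the initial state becomes locally constant.

**Theorem 4.4.** *Let $h$ and $\tilde h$ be defined by (4) with the same weights, from deterministic profiles $f$ and $f+\psi$ on $\mathbf L_n$, where $|\psi|\le K$. Put $\Delta=\tilde h-h$. For $a,b\in\mathbf L_0$ with finite heights,*

$$E\big[\,|\Delta(a)-\Delta(b)|\,;\ |h(a)-h(b)|\le K\big]\le2K\varepsilon_n(3K).$$

## 5. Examples and technical comments

*Existence of eternal solutions.* Let $z\to\infty$ in $\mathcal K_\delta$. By Lemma 8.2 below, the pairs $(\omega,\,G(\cdot,z)-G(0,z))$ are tight. Equation (5) and the nonanticipation property pass to weak limits, so Theorem 4.2 applies to every limit point. No stationarity or ergodicity is required.

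*Boundary directions.* Some restriction on $z$ is needed in Theorem 4.1. Take $a=e_1$, $b=e_2$ and $z=Ne_1+e_2$. The geodesics then meet at the maximum of a symmetric random walk of length about $N$, and this location is not tight.

*The role of the lattice.* On a regular tree, paths from two siblings never meet, although the difference of the two maxima can be tight [1]. Polynomial volume growth enters our proof most decisively in Lemma 6.2.

*Limitations.* We do not obtain a useful rate in Theorem 4.3. We do not prove that the eternal solution with a given slope is unique, and we do not treat undirected first-passage percolation.

## 6. Proof of an upper tail bound

This section establishes step 3 of the outline.

**Proposition 6.1.** *Fix $\theta>0$. For every sufficiently small $\eta>0$ and then all large $\ell$,*

$$P\{G(0,z)\ge g(z)+5\eta\ell\}\ge e^{-\theta\eta\ell}\qquad\text{for all }z\ge0\text{ with }|z|=\ell.$$

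We use a consequence of Cramér's theorem. Let $Y,Y_1,Y_2,\dots$ be i.i.d. and bounded below, with $Ee^{\theta Y}>1$ for some $\theta>0$. Then there is $c>0$ such that

$$P\{Y_1+\dots+Y_k\ge ck\}\ge e^{-\theta ck}\qquad\text{for all large }k. \tag{6}$$

Indeed, after truncation we may assume that $Y$ is bounded. Its rate function $I$ satisfies $\sup_v\{\theta v-I(v)\}=\log Ee^{\theta Y}>0$. Choose $0<c<v$ with $I(v)<\theta c$, and apply the large deviation lower bound to $(c,\infty)$.

Let $\Sigma=\{u\in\mathbf R^\nu_+:|u|=1\}$. The next lemma also holds for $\nu=1$.

**Lemma 6.2.** *Let $m\in\mathbf R^\nu$ and $W(x,y)=G(x,y)-m\cdot(y-x)$. Suppose that, for some $\theta>0$, $Ee^{\theta W(0,z)}\le1$ for all $z\ge0$. Then $m\cdot u>g(u)$ for all $u\in\Sigma$.*

*Proof.* Suppose that $m\cdot u\le g(u)$ for some $u\in\Sigma$. Let $\theta_*$ be the supremum of the values $\theta$ that satisfy the hypothesis. It is finite because the weights are unbounded. Put $V=\theta_*W$ and $V(z)=V(0,z)$. Fatou's lemma gives $Ee^{V(z)}\le1$ for all $z\ge0$.

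*Step 1. A maximal inequality.* For $s>0$,

$$P\{V(z)\ge s\text{ for some }z\ge0\}\le e^{-s}. \tag{7}$$

Let $p$ be the probability that such a $z$ exists with $|z|\le M$. Stop at the first level containing one, choose one there, and restart from it with the independent weights on later levels. After $k$ rounds, superadditivity gives

$$p^k\le P\Big\{\max_{|z|\le kM}V(z)\ge ks\Big\}\le(kM+1)^\nu e^{-ks}.$$

Take $k$th roots, then let $k\to\infty$ and $M\to\infty$.

*Step 2. Many sites can be reached.* For all $\beta>0$ and $n\ge1$,

$$\sum_{z\ge0,\,|z|=n}Ee^{\beta V(z)}\ge1. \tag{8}$$

If the sum were $\rho<1$, splitting paths at levels $n,2n,\dots$ would give $E\max_{|z|=kn}e^{\beta V(z)}\le\rho^k$. But (3) and $m\cdot u\le g(u)$ imply $\max_{|z|=kn}V(z)\ge-o(k)$ almost surely.

Let $N$ be large and $\mathcal R=\{z\ge0:1\le|z|\le N\}$, so that $\#\mathcal R\le N^{\nu+1}$. Set

$$\epsilon=\frac1{8(\nu+1)},\qquad A=2(\nu+1)\log N,\qquad B=8(\nu+1)^2\log N.$$

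By (8), $\sum_{z\in\mathcal R}Ee^{(1-\epsilon)V(z)}\ge N$. The events $\{V(z)<-A\}$ contribute at most 1 to this sum. So do the events $\{V(z)>B\}$, because $Ee^{V(z)}\le1$. Cut $[-A,B]$ into $O(\log N)$ intervals of length at most 1. The left endpoint $\tau$ of one of them satisfies

$$\sum_{z\in\mathcal R}P\{V(z)\ge\tau\}\ge N^{1-o(1)}e^{-(1-\epsilon)\tau}\ge N^{3/4-o(1)}e^{-\tau}. \tag{9}$$

*Step 3. Attaching a peak.* Put $Q=8(\nu+1)^2+2(\nu+1)$ and $\beta=1+1/(8Q)$. By the definition of $\theta_*$, some $z_0$ has $Ee^{\beta V(z_0)}>1$. Apply (6) along the multiples of $z_0$. We obtain a vector $w$ with $|w|=O(\log N)$ and a number $s\in[Q\log N,\,Q\log N+O(1)]$ such that $p=P\{V(w)\ge s\}$ satisfies

$$N^{-1/8-o(1)}e^{-s}\le p\le e^{-s}\le N^{-Q}.$$

Restrict $\mathcal R$ to one residue class modulo $(|w|+1)\mathbf Z^\nu$. A suitable class retains (9), since there are only $N^{o(1)}$ classes. Within a class the events $F_z=\{V(z,z+w)\ge s\}$ are independent. Each $F_z$ is also independent of $V(z)$. Bonferroni's inequality gives

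$$P\Big(\bigcup_z\{V(z)\ge\tau\}\cap F_z\Big)\ge p\big(N^{3/4-o(1)}e^{-\tau}-N^{2\nu+2}p\big)\ge N^{5/8-o(1)}e^{-\tau-s}.$$

The last inequality uses $N^{2\nu+2}p\le e^{-B}\le e^{-\tau}$. On the union, $V(z+w)\ge\tau+s>0$ for some $z$. This contradicts (7) for large $N$. ∎

*Proof of Proposition 6.1.* We may assume $\theta\le\theta_0$. It suffices to prove the bound with $7\theta$ in place of $\theta$. For $u\in\mathbf R_+^\nu$ define

$$g_\theta(u)=\sup\big\{(\theta r)^{-1}\log Ee^{\theta G(0,z)}:\ r>0,\ z\in\mathbf Z^\nu,\ 0\le z\le ru\big\}.$$

This is finite because $Ee^{\theta G(0,z)}\le(\nu Ee^{\theta\omega_0})^{|z|}$. It is homogeneous. It is concave because $z\mapsto\log Ee^{\theta G(0,z)}$ is superadditive.

Fix $u\in\Sigma$, and restrict attention to the coordinates on which $u$ is positive. In that coordinate subspace $g_\theta$ has a supergradient $m$ at $u$. By homogeneity, $g_\theta(v)\le m\cdot v$ there, with equality at $u$. Lemma 6.2 applies to the corresponding sublattice and yields $g_\theta(u)>g(u)$.

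Hence there are $z_0\le ru$ and $\bar g>g(u)$ with $\log Ee^{\theta G(0,z_0)}>\theta r\bar g$. Increase $r$ slightly, keeping this inequality. Then $u$ has a neighborhood $U$ in $\Sigma$ on which $z_0\le ru'$ and $g(u')\le\bar g$. Let $c$ be given by (6) for $Y=G(0,z_0)-r\bar g$.

Take $\eta<c/(7r)$ and $k=\lceil6\eta\ell/c\rceil$. If $z/\ell\in U$ and $\ell$ is large, then $z-kz_0\ge(1-kr/\ell)z\ge0$. Consequently $g(z-kz_0)\ge g(z)-kr\bar g$. The two events

$$G(0,kz_0)\ge kr\bar g+6\eta\ell,\qquad G(kz_0,z)\ge g(z-kz_0)-\eta\ell$$

are independent. By (6) and (3), their probabilities are at least $e^{-\theta ck}$ and $1/2$. Together they imply $G(0,z)\ge g(z)+5\eta\ell$, and $\frac12e^{-\theta ck}\ge e^{-7\theta\eta\ell}$ for large $\ell$. Finitely many neighborhoods $U$ cover $\Sigma$. ∎

## 7. Proof of a stability estimate for the maximizer

Fix $a,b,f$ as in the definition of $\varepsilon_n(K)$. A path is *admissible* if it starts at $a$ or $b$ and ends at a site of $\mathbf L_n$ where $f$ is finite. Its score is

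$$S(\pi)=\sum_{k=0}^n\omega_{\pi_k}+f(\pi_n).$$

Let $T$ be the maximal score. We call the maximizing path $\gamma$ the *leader*.

We create bounded defects as follows. Independently at each site, toss a fair coin. On heads, let $\omega_x^\circ$ be a fresh sample from the conditional law of $\omega_x$ given its integer part. On tails, let $\omega_x^\circ=\omega_x$. The pair $(\omega_x,\omega_x^\circ)$ is exchangeable, and $|\omega_x-\omega_x^\circ|<1$.

A superscript $[k]$ will indicate that $\omega$ has been replaced by $\omega^\circ$ on level $k$ only. Define

$$\Gamma_k=T^{[k]}-\max\{S^{[k]}(\pi):\pi\text{ admissible},\ \pi_n=\gamma_n\}\in[0,2].$$

This is the gain obtained, after the defect is inserted, by allowing the endpoint of the maximizer to move.

**Proposition 7.1.** *As $n\to\infty$, $n^{-1}\sum_{k=1}^nE\Gamma_k\to0$ uniformly in $a,b,f$.*

Fix $\epsilon\in(0,1)$ and put $\theta=\epsilon^2/8$. Fix $\eta$ as in Proposition 6.1. We take $\ell$ large and set

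$$s=\eta\ell,\qquad t=\lfloor s/2\rfloor.$$

The number $n$ tends to infinity last. None of the thresholds below depends on $a,b,f$.

### 7.1. There are few competitors

Call a pair $y\le y'$ with $|y'-y|=\ell$ *ordinary* if $G(y,y')\le g(y'-y)+s$. For $0\le i\le n-\ell$, let $o_i$ be the probability that $(\gamma_i,\gamma_{i+\ell})$ is not ordinary.

**Lemma 7.2.** *For large $\ell$ and then large $n$, $\sum_io_i\le2\epsilon n$.*

*Proof.* Let $q_\ell$ be the largest probability that a deterministic pair is not ordinary. Truncate the weights at $\ell^{1/4}$ and apply McDiarmid's inequality, treating each level as one variable. Since $EG(0,z)\le g(z)$,

$$q_\ell\le\exp(-2\eta^2\ell^{1/2})+(\ell+1)^\nu P\{\omega_0>\ell^{1/4}\}.$$

We may therefore assume that $2(\ell+1)^\nu q_\ell^\epsilon<1$.

Fix $r\in\{0,\dots,\ell-1\}$. Admissible paths produce at most $2(\ell+1)^{\nu(n/\ell+1)}$ sequences $(\pi_r,\pi_{r+\ell},\dots)$. A given sequence contains at least $\epsilon n/\ell$ consecutive pairs that are not ordinary with probability at most $(2q_\ell^\epsilon)^{n/\ell}$. Sum over sequences and over $r$. With probability tending to one, $(\gamma_i,\gamma_{i+\ell})$ is ordinary for all but $\epsilon n$ values of $i$. ∎

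Let $\mathcal C_i$ be the set of sites $\pi_i$, as $\pi$ ranges over admissible paths for which $S(\pi)\ge T-s$ and $(\pi_i,\pi_{i+\ell})$ is ordinary.

**Lemma 7.3.** *For large $\ell$, $P\{\#\mathcal C_i>e^{2\theta s}\}\le2o_i+\epsilon$.*

*Proof.* Replace all weights on levels $i+1,\dots,i+\ell$ by independent copies. Mark the resulting quantities with a tilde.

Suppose that $\#\mathcal C_i>e^{2\theta s}$. For large $\ell$, at least $e^{\theta s}$ sites of $\mathcal C_i$ lie in one residue class modulo $(\ell+1)\mathbf Z^\nu$. Choose a witnessing path for each. The associated boxes $[\pi_i,\pi_{i+\ell}]$ are disjoint. By Proposition 6.1, with conditional probability at least $1-e^{-1}$, one of these paths satisfies

$$\tilde G(\pi_i,\pi_{i+\ell})\ge g(\pi_{i+\ell}-\pi_i)+5s.$$

Replacing its passage through the box by the new geodesic shows that $\tilde T\ge T+3s$. By exchangeability,

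$$P\{\#\mathcal C_i>e^{2\theta s}\}\le2P\{\tilde T\ge T+3s\}=2P\{T\ge\tilde T+3s\}.$$

On the other hand, $\tilde T\ge T-2s$ whenever $(\gamma_i,\gamma_{i+\ell})$ is ordinary and $\tilde G(\gamma_i,\gamma_{i+\ell})\ge g(\gamma_{i+\ell}-\gamma_i)-s$. By (3), the second condition fails with probability at most $\epsilon/2$ when $\ell$ is large. ∎

### 7.2. The effect of several defects

Take an integer $L>\ell$, and put $M=2Lt+\ell$. For $0\le i\le n-M$, set

$$i'=i+2Lt,\qquad k_j=i+(2j-1)L\quad(1\le j\le t).$$

Let $\omega'$ be obtained by replacing $\omega$ with $\omega^\circ$ on the levels $k_1,\dots,k_t$. Quantities computed from $\omega'$ carry a prime. Write $X=(\gamma_i,\gamma_{i'})$, and define

$$\kappa_i=E[G(X)-G'(X)].$$

For a deterministic pair of endpoints this expectation would vanish. We bound it from both sides.

**Lemma 7.4.** *For large $\ell$, $\kappa_i\le t(4\epsilon+3o_i+3o_{i'})$.*

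*Proof.* Let $\mathcal F$ be generated by the coins, the integer parts of the weights, and all weights that are not resampled in forming $\omega'$. Given $\mathcal F$, the environments $\omega$ and $\omega'$ are independent and identically distributed.

For a deterministic pair $\xi\in\mathbf L_i\times\mathbf L_{i'}$ with finite passage time, put $Z(\xi)=G(\xi)-E[G(\xi)\mid\mathcal F]$. Then $|Z(\xi)|\le t$. Since $X$ is a function of $\omega$, we have $\kappa_i=EZ(X)$. McDiarmid's inequality, applied to the $t$ resampled levels, gives

$$P\{Z(\xi)>\epsilon t\mid\mathcal F,\omega'\}\le e^{-2\epsilon^2t}. \tag{10}$$

Every score changes by at most $t$, so $S'(\gamma)\ge T'-2t\ge T'-s$. Because $L>\ell$, none of the $\ell$ levels following $i$ or $i'$ is resampled. Thus $X\in\mathcal C_i'\times\mathcal C_{i'}'$, except with probability $o_i+o_{i'}$.

This product set is determined by $\omega'$. By Lemma 7.3 it has at most $e^{4\theta s}$ elements, except with probability $2o_i+2o_{i'}+2\epsilon$. For large $\ell$ we have $e^{4\theta s-2\epsilon^2t}\le\epsilon$. A union bound in (10) therefore yields

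$$P\{Z(X)>\epsilon t\}\le3o_i+3o_{i'}+3\epsilon.$$

The bound $Z(X)\le t$ completes the proof. ∎

Let $\rho_k$ be the number of levels at which the leaders for $\omega$ and $\omega^{[k]}$ differ.

**Lemma 7.5.**

$$\kappa_i\ge\sum_{j=1}^tE\Gamma_{k_j}-2te^{4t}\sum_{j=1}^tP\{L<\rho_{k_j}\le2Lt\}.$$

*Proof.* Put

$$\zeta_k=G(\gamma_{k-L},\gamma_{k+L})-G^{[k]}(\gamma_{k-L},\gamma_{k+L}),$$

so that $|\zeta_k|\le1$. The number $T-\zeta_k$ is the $\omega^{[k]}$-score of an admissible path ending at $\gamma_n$. Hence $\Gamma_k\le T^{[k]}-T+\zeta_k$. Since $T^{[k]}$ and $T$ have the same law,

$$E\Gamma_k\le E\zeta_k. \tag{11}$$

Let $\omega^j$ be the environment with only the levels $k_1,\dots,k_j$ replaced. Let $\beta^j$ be its geodesic from $\gamma_i$ to $\gamma_{i'}$. By uniqueness of geodesics, the set of levels where $\beta^{j-1}$ and $\beta^j$ differ is either empty or an interval containing $k_j$. Let $\mathcal B$ be the event that one of these intervals has more than $L$ elements.

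Off $\mathcal B$, every $\beta^j$ passes through all the sites $\gamma_i,\gamma_{i+2L},\dots,\gamma_{i'}$. In that case

$$G(X)-G'(X)=\sum_j\zeta_{k_j}.$$

Both sides are always bounded by $t$ in absolute value. In view of (11), it remains to show that

$$P(\mathcal B)\le e^{4t}\sum_jP\{L<\rho_{k_j}\le2Lt\}. \tag{12}$$

On the event $\mathcal B\cap\{X=(x,x')\}$, add $2t$ to both $\omega_x$ and $\omega_{x'}$. These sites are not on resampled levels, so (2) applies, with total factor $e^{-4t}$.

After the shift, in every environment $\omega^j$, the path $\gamma$ scores at least $T+3t$. Here $T$ is the maximum before the shift. Any path that misses $x$ or $x'$ scores less than $T+3t$. Thus the leader of each $\omega^j$ passes through $x$ and $x'$. It follows $\beta^j$ between them, and its remaining parts do not depend on $j$.

Consequently, for some $j$, the leaders of $\omega^{j-1}$ and $\omega^j$ differ at more than $L$ and at most $2Lt$ levels. The shifted events are disjoint for distinct $(x,x')$, because the leader identifies this pair. Finally, $(\omega^{j-1},\omega^j)$ has the law of $(\omega,\omega^{[k_j]})$. Summing over $(x,x')$ proves (12). ∎

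*Proof of Proposition 7.1.* Let $R=\lceil te^{4t}/\epsilon\rceil$ and $L_r=(\ell+1)(2t)^r$. The intervals $(L_r,2tL_r]$, $0\le r<R$, are disjoint. Hence one choice $L=L_r$ satisfies

$$\sum_{k=1}^nP\{L<\rho_k\le2Lt\}\le n/R.$$

The choice may depend on $n,a,b,f$, but $M$ is bounded in terms of $\epsilon$ and $\ell$.

Sum Lemmas 7.4 and 7.5 over $0\le i\le n-M$, and use Lemma 7.2. Each level $k\in[M,n-M]$ occurs exactly $t$ times as a $k_j$, and no level occurs more often. Therefore

$$t\sum_{k=M}^{n-M}E\Gamma_k\le16\epsilon tn+2t^2e^{4t}n/R\le18\epsilon tn.$$

Since $\Gamma_k\le2$, we obtain $\sum_{k=1}^nE\Gamma_k\le18\epsilon n+4M$. Let $n\to\infty$ and then $\epsilon\to0$. ∎

## 8. Proof of the coalescence theorems

We keep the notation for scores and defects from Section 7. We first show that disjoint maximizers can rarely be joined at a very small cost. Define

$$\sigma_j=h(b)-G(b,\gamma_j^a)-h(\gamma_j^a)\in[0,\infty],\qquad0\le j\le n.$$

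This is the loss incurred by forcing the path from $b$ through $\gamma_j^a$. It is nonincreasing in $j$, and $\sigma_0=\infty$.

**Lemma 8.1.** *If $1/\delta$ is a positive integer, then $P\{\gamma^a\cap\gamma^b=\emptyset,\ \sigma_n<\delta\}\le e\delta$.*

*Proof.* On this event, let $j$ be the first index with $\sigma_j<\delta$. Let $A_w$ be the subevent on which $\gamma^a_j=w$. Disjointness and uniqueness of maximizers give $\sigma_j>0$.

The geodesic from $b$ to $w$ does not meet $\gamma^a$ before $w$. Indeed, a meeting at level $j'<j$ would give $\sigma_{j'}=\sigma_j$.

On $A_w$, add $q\delta$ to $\omega_w$, where $q\in\{1,\dots,1/\delta\}$. The path $\gamma^a$ is unchanged, and $\gamma^b$ now meets it first at $w$. Moreover, the new $\gamma^b$ beats the best path from $b$ avoiding $w$ by

$$q\delta-\sigma_j\in((q-1)\delta,q\delta).$$

The shifted configuration therefore determines both $w$ and $q$, so the shifted events are disjoint. By (2), $\delta^{-1}e^{-1}\sum_wP(A_w)\le1$. ∎

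*Proof of Theorem 4.3.* Suppose that $\varepsilon_n(K)>p>0$ for infinitely many $n$. For each such $n$, choose $a,b,f$ for which the probability in the definition exceeds $p$. The constants below do not depend on $n,a,b,f$.

Fix $\delta\le p/(2e)$ with $1/\delta$ an integer. By Lemma 8.1, the event

$$A_0=\{\gamma^a\cap\gamma^b=\emptyset,\ |h(a)-h(b)|\le K,\ \sigma_n\ge\delta\}$$

has probability at least $p/2$. Write $\operatorname{frac}$ for the fractional part, and choose $\alpha\in(0,1/4)$ such that

$$P\{\operatorname{frac}(\omega_0)>1-4\alpha\}\le(8\nu)^{-2}. \tag{13}$$

The event $A_0$ and the heights $h(a),h(b)$ do not involve $\omega_a$ or $\omega_b$. By (1), the density of $\omega_a-\omega_b$ is bounded below on compact sets. Hence

$$A=A_0\cap\{0<\omega_a+h(a)-\omega_b-h(b)\le\alpha\}$$

has probability at least some $p'>0$. On $A$ the leader is $\gamma^a$, and $S(\gamma^b)\ge T-\alpha$.

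Call a site *near-optimal* if it lies on an admissible path of score at least $T-1$. Let $N_k$ be the number of such sites on level $k$. Adding 1 to the weight of a near-optimal site puts it on a maximizing path. Thus (2) gives

$$EN_k\le e\sum_{y\in\mathbf L_k}P\{y\in\gamma\}=e.$$

Set $N=\lceil8e/p'\rceil$, and let

$$A_k'=A\cap\{N_k\le N,\ \operatorname{frac}(\omega_{\gamma^b_k})\le1-4\alpha\}.$$

By (13), the probability that some admissible path has fractional part above $1-4\alpha$ on more than half of the levels $1,\dots,n$ is at most $2\nu^n2^n(8\nu)^{-n}$. Also $P\{N_k>N\}\le p'/8$. For large $n$ it follows that

$$\sum_{k=1}^nP(A_k')\ge np'/4. \tag{14}$$

Condition on $\omega\in A_k'$, and write $y=\gamma_k^b$. Consider the event that $\operatorname{frac}(\omega_y^\circ)\ge1-\alpha$ and that all other near-optimal sites on level $k$ keep their weights. By (1), a fresh sample lands in the top portion of length $\alpha$ of its unit interval with probability at least $\alpha/e$. So this event has conditional probability at least $2^{-N}\alpha/e$.

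On this event the weight of $y$ rises by at least $3\alpha$, and hence $T^{[k]}\ge T+2\alpha$. Every path avoiding $y$ still scores at most $T$. A path through $y$ that ends at $\gamma_n=\gamma_n^a$ falls short of $T^{[k]}$ by at least

$$h(y)-G(y,\gamma_n)-f(\gamma_n)\ge\sigma_n\ge\delta.$$

Here we used $h(b)=G(b,y)+h(y)$ and superadditivity. Therefore $\Gamma_k\ge\min(2\alpha,\delta)$.

Together with (14), this bounds $n^{-1}\sum_kE\Gamma_k$ below by a positive constant, contrary to Proposition 7.1. ∎

For Theorem 4.1 we need tightness of the height increments.

**Lemma 8.2.** *For fixed $a,b$ and $\delta$, $E|G(a,z)-G(b,z)|$ is bounded over all $z\in\mathcal K_\delta$ with $|z|$ sufficiently large.*

*Proof.* Let $v\ge0$ with $v_j\ge1$. Nonnegativity of the weights gives $G(0,v)\ge G(e_j,v)$.

For $1\le k\le v_j$, delete the hyperplane $\{x_j=k\}$ and translate the weights beyond it by $-e_j$. The resulting environment is again i.i.d. Removing the $k$th $e_j$-step from $\gamma(0,v)$ produces a path to $v-e_j$. In the new environment this path collects at least $G(0,v)$ minus the weight that $\gamma(0,v)$ collected in the deleted hyperplane. Averaging over $k$ gives

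$$EG(e_j,v)=EG(0,v-e_j)\ge(1-1/v_j)EG(0,v).$$

Hence $E|G(0,v)-G(e_j,v)|\le g(v)/v_j$. Join $a$ to $b$ by nearest-neighbor steps and use translation invariance. ∎

*Proof of Theorem 4.1.* First suppose that $|a|=|b|=k$. Take the profile $f(y)=G(y,z)$ on $\mathbf L_n$. It is independent of the weights on levels up to $n$. The maximizers in (4) are the initial segments of $\gamma(a,z)$ and $\gamma(b,z)$.

Condition on $f$, and apply Lemma 8.2 with Markov's inequality. For large $n$, the probability in the theorem is at most $\varepsilon_{n-k}(K)+C/K$, uniformly in $z$. Let $n\to\infty$ and then $K\to\infty$.

If $|a|<|b|$, the geodesic from $a$ crosses level $|b|$ at one of finitely many sites. Apply the preceding case to each of them. ∎

*Proof of Theorem 4.2.* Let $|a|=|b|=k$. Iterating (5) gives (4), with $f$ equal to the restriction of $h$ to $\mathbf L_n$. Subtracting the value of $f$ at one site changes neither the maximizers nor $h(a)-h(b)$. The resulting profile is independent of the weights on levels up to $n$. Thus

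$$P\{\gamma^a\cap\gamma^b=\emptyset,\ |h(a)-h(b)|\le K\}\le\varepsilon_{n-k}(K).$$

Let $n\to\infty$ and then $K\to\infty$. There are countably many pairs of sites, and any two of the geodesics eventually reach a common level. ∎

*Proof of Theorem 4.4.* For $0\le r\le1$, let $h_r$ and $\gamma^{x,r}$ correspond to the profile $f+r\psi$. The function $r\mapsto h_r(x)$ is the maximum of finitely many affine functions. Hence the defect is determined by the maximizers:

$$\Delta(x)=\int_0^1\psi(\gamma_n^{x,r})\,dr.$$

The integrands for $a$ and $b$ agree whenever the two maximizers meet, and they always differ by at most $2K$. On the event $|h(a)-h(b)|\le K$, we have $|h_r(a)-h_r(b)|\le3K$ for all $r$. Fubini's theorem and the definition of $\varepsilon_n(3K)$ give the result. ∎
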